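\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\title[Inclusions from dense amenable subgroups]{Inclusions of von Neumann algebras from dense amenable groups of transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vn}{{\text{\rm VN}}}
\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\tto}{{\text{\rm{II}}}_{1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a countable amenable group of measure preserving transformations of a probability space $X$. If no nontrivial element of $\Gamma$ has an open centralizer in the weak closure of $\Gamma$, then the inclusion $\vn(\Gamma)\subseteq L^\infty(X)\rtimes\Gamma$ depends only on that closure. This gives a negative answer to the rigidity question of Chifan and Das for profinite actions, and also for weakly mixing actions. If $\Gamma$ acts freely and is not discrete in the weak topology, then some automorphism of the inclusion moves $L^\infty(X)$ out of its unitary conjugacy class. In particular, the automorphism conjecture of Neshveyev and St\o rmer fails for the generic transformation.
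\end{abstract}

\maketitle

\section{Introduction}

If $\Gamma$ is a countable group of measure preserving transformations of a standard probability space $(X,\mu)$, then the crossed product
$$\cl M_\Gamma=L^\infty(X,\mu)\rtimes\Gamma$$
is generated by two subalgebras, $\cl C=L^\infty(X,\mu)$ and the group von Neumann algebra $\vn(\Gamma)$. For a free action, the position of $\cl C$ records exactly the orbit equivalence relation. Our subject is the information carried by the position of $\vn(\Gamma)$. Two actions are called {\it conjugate} if they correspond under an isomorphism of the spaces and an isomorphism of the groups.

Neshveyev and St\o rmer \cite{NS} conjectured that a free weakly mixing action of an abelian group is determined up to conjugacy by the inclusion $\vn(\Gamma)\subseteq\cl M_\Gamma$. Their stronger conjecture asserts that every automorphism of this inclusion carries $\cl C$ to a unitary conjugate of itself. Popa \cite[Theorem 0.7]{Po2} proved rigidity for clustering actions, such as Bernoulli shifts, of arbitrary groups.

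Chifan and Das \cite[Question 1.1]{CD} asked which free ergodic actions of infinite conjugacy class (ICC) groups are determined by the inclusion. They proved that this is so for nontrivial mixing extensions of free distal actions. They left open the case of compact, and even of profinite, actions, where they expected a positive answer. The answer turns out to be negative, and the reason has nothing to do with compactness.

Give $\Aut(X,\mu)$ the weak topology, and denote the closure of $\Gamma$ by $\overline\Gamma$. Call $\Gamma$ {\it locally ICC} if it is nontrivial and no element $s\ne e$ of $\Gamma$ has an open centralizer in $\overline\Gamma$. This holds whenever $\Gamma$ is ICC and $\overline\Gamma$ is compact or connected.

\begin{theorem}\label{main0}
Let $\Gamma$ and $\Lambda$ be countable amenable locally ICC subgroups of $\Aut(X,\mu)$ with $\overline\Gamma=\overline\Lambda$. Then there is a trace preserving isomorphism $\theta:\cl M_\Gamma\to\cl M_\Lambda$ such that $\theta(\vn(\Gamma))=\vn(\Lambda)$.
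\end{theorem}

\begin{corollary}\label{examples}
\begin{itemize}
\item[(a)] Infinitely many pairwise non-isomorphic solvable ICC groups have free ergodic profinite actions which define one and the same inclusion, up to isomorphism.
\item[(b)] The ICC group $\bb Z\wr\bb Z^2$ has a continuum of pairwise non-conjugate free weakly mixing actions which define one and the same inclusion, up to isomorphism.
\end{itemize}
\end{corollary}

Our other main result (Theorem \ref{auto}) concerns all free actions of amenable groups. It shows that if every automorphism of the inclusion preserves $\cl C$ up to unitary conjugacy, then $\Gamma$ is discrete in $\Aut(X,\mu)$. So rigidity in the sense of \cite{CD}, where the conjugacy must be compatible with the given isomorphism, fails for {\it every} free compact action of an infinite amenable group. The stronger conjecture of \cite{NS} fails for every rigid weakly mixing transformation.

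One step of the proof resembles the method by which Robertson \cite{Ro} proved singularity of the masas associated with flat tori. There, square summability of Fourier coefficients reduces a question about unitaries to the question whether a small subset of the group, the cyclic group of a regular geodesic, is covered by finitely many cosets \cite[Theorem 3.1 and Lemma 3.4]{Ro}. Here the small subset is a neighbourhood of the identity transformation, and the cosets are those of centralizers. The conclusion (Lemma \ref{irr}) is that the elements of $\vn(\Gamma)$ which almost commute with $\cl C$ form an irreducible subfactor of the ultrapower. Popa's free independence theorem and Elliott's intertwining argument then lead to Theorem \ref{main0}.

The closest earlier results are two uniqueness theorems. Golodets and Sinel'shchikov \cite{GS} proved that a cocycle of the hyperfinite equivalence relation with dense range in a given locally compact group is essentially unique, and Theorem \ref{main0} may be read as an analogue for group algebras. Masuda and Tomatsu \cite{MT} proved that a compact group has only one minimal action on the hyperfinite $\tto$ factor. For ergodic actions with $\overline\Gamma$ compact, Theorem \ref{main0} can also be deduced from their work, although the bearing of this on \cite{CD} seems to have gone unnoticed. That route depends on compactness, whereas our proof covers closures which are not even locally compact.

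The question of \cite{CD} for mixing actions is not settled here, nor is the case of compact actions of groups with property (T).

\section{Preliminaries}

Identify $\Aut(X,\mu)$ with the group of trace preserving automorphisms of $\cl C$. It is a Polish group, in which $g_n\to g$ means that $\|g_n(c)-g(c)\|_2\to0$ for every $c\in\cl C$. The algebra $\cl M_\Gamma$ has canonical trace $\tau$, and canonical unitaries $u_g$ satisfying $u_gcu_g^*=g(c)$. All limits of operators are taken in $\|\cdot\|_2$, unless the operator norm is mentioned.

For $x\in\vn(\Gamma)$, write $\hat x(g)=\tau(xu_g^*)$. If $c\in\cl C$ and $g\in\Aut(X,\mu)$, then
\begin{equation}\label{degree}
\tau(xc)=\tau(x)\tau(c),\qquad
\|xc-g(c)x\|_2^2=\sum_{k\in\Gamma}|\hat x(k)|^2\,\|k(c)-g(c)\|_2^2 .
\end{equation}
The first identity implies that, for a unitary $c\in\cl C$,
$$\tau\big(c^*(xc-g(c)x)\big)=\tau(x)\big(1-\tau(c^*g(c))\big).$$
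If $g\ne e$, we may choose $c$ with $g(c)\ne c$. This gives a constant $K_g$ such that
\begin{equation}\label{trace}
|\tau(x)|\le K_g\,\|xc-g(c)x\|_2,\qquad x\in\vn(\Gamma).
\end{equation}

For the rest of this section, $\Lambda$ is a countable locally ICC subgroup of $\Aut(X,\mu)$. The following lemma resembles the covering condition in \cite[Lemma 3.4]{Ro}.

\begin{lemma}\label{avoid}
Let $S$ be a finite subset of $\Lambda\setminus\{e\}$ and let $U$ be a neighbourhood of $e$ in $\Aut(X,\mu)$. Then $gSg^{-1}\cap S=\emptyset$ for some $g\in\Lambda\cap U$.
\end{lemma}

\begin{proof}
For $s,t\in S$, the set $\{g\in\overline\Lambda\,:\,gsg^{-1}=t\}$ is either empty or a coset of the centralizer of $s$. That centralizer is a closed subgroup which is not open, so it is nowhere dense. Finitely many closed nowhere dense sets cannot cover $U\cap\overline\Lambda$. The interior of $U\cap\overline\Lambda$ therefore has a nonempty open subset which avoids them all, and this subset meets $\Lambda$.
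\end{proof}

In particular $\Lambda$ is ICC, and $\vn(\Lambda)$ is a $\tto$ factor. Fix a free ultrafilter $\omega$ on $\bb N$, and consider the tracial ultrapowers
$$\cl N=\vn(\Lambda)^\omega\subseteq\cl M_\Lambda^\omega .$$
Regard $\cl C$ as an algebra of constant sequences. For $g\in\overline\Lambda$, put
$$\cl N_g=\{x\in\cl N\,:\,xc=g(c)x\ \text{ for all } c\in\cl C\},\qquad \cl Q=\cl N_e=\cl C'\cap\cl N .$$
Then $\cl N_g\cl N_h\subseteq\cl N_{gh}$ and $\cl N_g^*=\cl N_{g^{-1}}$. Each $\cl N_g$ contains a unitary, namely $(u_{g_n})_n$, where $g_n\in\Lambda$ and $g_n\to g$. By (\ref{trace}), the trace vanishes on $\cl N_g$ if $g\neq e$.

\begin{lemma}\label{irr}
The algebra $\cl Q$ is a $\tto$ factor and $\cl Q'\cap\cl N=\bb C1$.
\end{lemma}

\begin{proof}
Let $x=(x_n)_n\in\cl Q'\cap\cl N$ have trace zero. We may assume that $\tau(x_n)=0$ for each $n$. Since $\hat x_n\in\ell^2(\Lambda)$, there is a finite set $S_n\subset\Lambda\setminus\{e\}$ with
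$$\sum_{k\notin S_n}|\hat x_n(k)|^2<1/n .$$
By Lemma \ref{avoid}, we can choose $g_n\in\Lambda$ so that $g_n\to e$ and $g_nS_ng_n^{-1}\cap S_n=\emptyset$. The unitary $v=(u_{g_n})_n$ lies in $\cl Q$, and $vxv^*$ is orthogonal to $x$. But $vxv^*=x$, so $x=0$.

It follows that $\cl Q$ is a factor. It is not finite dimensional, since a matrix subalgebra of a $\tto$ factor has nontrivial relative commutant.
\end{proof}

We need the following theorem of Popa. It goes back to \cite{Po1}, and the form given here is a special case of \cite[Theorem 0.1]{Po3}.

\begin{theorem}\label{popa}
Let $\cl Q\subseteq\cl N$ be $\tto$ factors with $\cl Q'\cap\cl N=\bb C1$, and let $\cl P\subseteq\cl N$ be a countably generated von Neumann subalgebra. Then $\cl Q^\omega$ contains a Haar unitary which is $\ast$-free from $\cl P$ in $\cl N^\omega$.
\end{theorem}

We also use a standard fact about $\ast$-free Haar unitaries $y_1,\dots,y_m$. The operator $m^{-1/2}(y_1+\dots+y_m)$ has norm at most $2$ \cite{AO}. As $m\to\infty$, it converges in $\ast$-distribution to a circular element, and a circular element has trivial kernel \cite{VDN}.

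\section{Isomorphism results for group subalgebras}\label{iso}

Until Theorem \ref{main} has been proved, $\Gamma$ and $\Lambda$ are countable amenable locally ICC subgroups of $\Aut(X,\mu)$ with the same closure. They may be equal. The symbols $\cl N$, $\cl N_g$ and $\cl Q$ refer to $\Lambda$.

An {\it asymptotic morphism} from $\Gamma$ to $\Lambda$ is a sequence of maps $f_n$ from $\Gamma$ to the unit ball of $\vn(\Lambda)$ such that $f_n(e)=1$ and
\begin{equation}\label{asym}
\|f_n(s)f_n(t)-f_n(st)\|_2\to0,\qquad \|f_n(s)c-s(c)f_n(s)\|_2\to0
\end{equation}
for all $s,t\in\Gamma$ and $c\in\cl C$. Every subsequence is again an asymptotic morphism. The formula $f(s)=(f_n(s))_n$ defines a homomorphism from $\Gamma$ to the invertible elements of $\cl N$, with $f(s)\in\cl N_s$. Each $f(s)$ is unitary, since it and its inverse are contractions.

\begin{lemma}\label{exist}
There is an asymptotic morphism from $\Gamma$ to $\Lambda$.
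\end{lemma}

\begin{proof}
Let $F$ be a nonempty finite subset of $\Gamma$. In $\cl Q$, choose a projection $p$ and a partition of unity $(p_h)_{h\in F}$, all of trace $1/|F|$. For $h\in F$, let $v_h$ be a unitary in $\cl N_h$. This exists because $h\in\overline\Lambda$. The projection $v_hpv_h^*$ lies in the factor $\cl Q$, so it is conjugate to $p_h$ by a unitary $z_h\in\cl Q$. Then $r_h=z_hv_hp$ satisfies
$$r_h\in\cl N_h,\qquad r_h^*r_h=p,\qquad r_hr_h^*=p_h .$$
For $s\in\Gamma$, define the partial isometry
$$f_F(s)=\sum_{h\in F\cap s^{-1}F}r_{sh}r_h^*\ \in\ \cl N_s .$$
Then $f_F(e)=1$. The product $f_F(s)f_F(t)$ is the sum of $r_{sth}r_h^*$ over those $h\in F$ for which $th$ and $sth$ lie in $F$. Hence
$$\|f_F(s)f_F(t)-f_F(st)\|_2^2\le |F\setminus t^{-1}F|/|F| .$$
Let $F$ run through a F\o lner sequence of $\Gamma$, and represent each $f_F(s)$ by a sequence of contractions. As $\Gamma$ is countable and $\cl C$ is separable in $\|\cdot\|_2$, a diagonal choice of representatives satisfies (\ref{asym}).
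\end{proof}

The next lemma is an approximate vanishing result for a $1$-cocycle with values in $\cl Q$. Results of this kind originate in Ocneanu's work \cite{Oc}, and free independence is applied to them by Popa in \cite{Po4}.

\begin{lemma}\label{unique}
If $(f_n)$ and $(f_n')$ are asymptotic morphisms from $\Gamma$ to $\Lambda$, then there are unitaries $w_n\in\vn(\Lambda)$ such that
$$\|w_nf_n(s)w_n^*-f_n'(s)\|_2\to0,\qquad \|w_ncw_n^*-c\|_2\to0$$
for all $s\in\Gamma$ and $c\in\cl C$.
\end{lemma}

\begin{proof}
Fix $\vp>0$ and finitely many elements $s$ and $c$. It suffices to show that, for every large $n$, some unitary makes all the corresponding norms less than $\vp$. If this fails, pass to a subsequence along which it fails for every $n$. Let $f$ and $f'$ be the resulting representations of $\Gamma$ in $\cl N$. A contradiction will follow once we have a unitary $w\in\cl Q$ with
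\begin{equation}\label{goal}
\|wf(s)w^*-f'(s)\|_2<\vp
\end{equation}
for the given elements $s$, because $w$ is represented by a sequence of unitaries.

Let $\cl P$ be the von Neumann algebra generated by $f(\Gamma)$ and $f'(\Gamma)$. By Lemma \ref{irr} and Theorem \ref{popa}, there is a Haar unitary $b\in\cl Q^\omega$ which is $\ast$-free from $\cl P$. Put
$$y_h=f'(h)\,b\,f(h)^*,\qquad h\in\Gamma .$$
Since $\cl N_h\cl Q\,\cl N_h^*\subseteq\cl Q$, we have $y_h\in\cl Q^\omega$. Moreover $f'(s)y_hf(s)^*=y_{sh}$.

We claim that the $y_h$ are $\ast$-free Haar unitaries. A nonempty reduced word in them has the form
$$a_0b^{\epsilon_1}a_1b^{\epsilon_2}\cdots b^{\epsilon_m}a_m,\qquad a_i\in\cl P,\quad \epsilon_i=\pm1 .$$
If $\epsilon_i\ne\epsilon_{i+1}$, then $a_i$ is $f(k)$ or $f'(k)$ for some $k\ne e$, so $\tau(a_i)=0$. If $\epsilon_i=\epsilon_{i+1}$, write $a_i$ as a scalar plus an element of trace zero. The scalar term merges two powers of $b$ of the same sign. Thus the word is a linear combination of terms $a_0xa_m$, where $x$ is an alternating product of nonzero powers of $b$ and trace zero elements of $\cl P$, and $x$ begins and ends with a power of $b$. Each such term has trace zero, by freeness. This proves the claim.

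Let $(F_n)$ be a F\o lner sequence of $\Gamma$, and put
$$Z_n=|F_n|^{-1/2}\sum_{h\in F_n}y_h .$$
Then $\|Z_n\|\le2$. Since the $y_h$ are orthonormal,
$$\|f'(s)Z_nf(s)^*-Z_n\|_2^2=|sF_n\triangle F_n|/|F_n|\to0 .$$
As $\Gamma$ is infinite, $|F_n|\to\infty$. Therefore $Z=(Z_n)_n$ is a circular element of $(\cl Q^\omega)^\omega$ which satisfies $f'(s)Z=Zf(s)$ for all $s$.

The operator $|Z|$ commutes with $f(\Gamma)$ and has trivial kernel. It follows that the polar part $W$ of $Z$ is a unitary in $(\cl Q^\omega)^\omega$ with $Wf(s)W^*=f'(s)$. Passing twice to unitary representatives of $W$ gives (\ref{goal}).
\end{proof}

Call a unital trace preserving $\ast$-homomorphism $\varphi:\cl M_\Gamma\to\cl M_\Lambda$ {\it admissible} if $\varphi(\vn(\Gamma))\subseteq\vn(\Lambda)$ and there are unitaries $W_n\in\vn(\Lambda)$ with
\begin{equation}\label{adm}
\varphi(c)=\lim_nW_ncW_n^*,\qquad c\in\cl C .
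\end{equation}
Conjugation by a unitary of $\vn(\Lambda)$ is admissible. A composite $\psi\varphi$ of admissible maps is admissible. Indeed, $\psi\varphi(c)$ is the limit of $\psi(W_n)\psi(c)\psi(W_n)^*$, and for each $n$ we can approximate $\psi$ on finitely many elements of $\cl C$ by using (\ref{adm}) for $\psi$.

The first part of the next proposition is proved by the reindexing argument of \cite{Ga}.

\begin{proposition}\label{emb}
There is an admissible map from $\cl M_\Gamma$ to $\cl M_\Lambda$. If $\varphi$ and $\varphi'$ are two such maps, then there are unitaries $v_n\in\vn(\Lambda)$ with $v_n\varphi(x)v_n^*\to\varphi'(x)$ for every $x\in\cl M_\Gamma$.
\end{proposition}

\begin{proof}
Enumerate $\Gamma$ as $s_1,s_2,\dots$, and let $c_1,c_2,\dots$ be dense in the unit ball of $\cl C$. Take an asymptotic morphism $(f_n)$ from Lemma \ref{exist}. For each $k$ there is an integer $n_k$ such that, whenever $n,n'\ge n_k$, some unitary $w\in\vn(\Lambda)$ satisfies
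\begin{equation}\label{cauchy}
\|wf_{n'}(s_i)w^*-f_n(s_i)\|_2<2^{-k},\qquad \|wc_iw^*-c_i\|_2<2^{-k},\qquad i\le k .
\end{equation}
For otherwise two subsequences of $(f_n)$ would violate Lemma \ref{unique}. We may assume that $n_1<n_2<\cdots$.

Let $w_k$ satisfy (\ref{cauchy}) for $n=n_k$ and $n'=n_{k+1}$, and put $W_k=w_1\cdots w_{k-1}$. Then the limits
$$\varphi(u_s)=\lim_kW_kf_{n_k}(s)W_k^*,\qquad \varphi(c)=\lim_kW_kcW_k^*$$
exist for all $s\in\Gamma$ and $c\in\cl C$. By (\ref{asym}), they form a covariant representation. By (\ref{degree}) and (\ref{trace}),
$$\tau(\varphi(c)\varphi(u_s))=\tau(c)\lim_k\tau(f_{n_k}(s))=\tau(cu_s).$$
Hence $\varphi$ extends to a trace preserving homomorphism on $\cl M_\Gamma$, which is admissible.

Now let $\varphi$ and $\varphi'$ be admissible, with unitaries $W_n$ and $W_n'$ as in (\ref{adm}). Then
$$f_n(s)=W_n^*\varphi(u_s)W_n,\qquad f_n'(s)=W_n'^*\varphi'(u_s)W_n'$$
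are asymptotic morphisms. Take $w_n$ from Lemma \ref{unique}, and put $v_n=W_n'w_nW_n^*$. The required convergence holds when $x=u_s$ and when $x\in\cl C$. It therefore holds on the $\ast$-algebra which these elements generate, and on $\cl M_\Gamma$ by density.
\end{proof}

We can now establish Theorem \ref{main0}. The remaining step is Elliott's approximate intertwining \cite{El}, in the trace norm.

\begin{theorem}\label{main}
Let $\Gamma$ and $\Lambda$ be countable amenable locally ICC subgroups of $\Aut(X,\mu)$ with $\overline\Gamma=\overline\Lambda$. Then there is a trace preserving isomorphism $\theta:\cl M_\Gamma\to\cl M_\Lambda$ such that $\theta(\vn(\Gamma))=\vn(\Lambda)$.
\end{theorem}

\begin{proof}
By Proposition \ref{emb}, there are admissible maps $\varphi_1:\cl M_\Gamma\to\cl M_\Lambda$ and $\psi:\cl M_\Lambda\to\cl M_\Gamma$. For any admissible $\varphi:\cl M_\Gamma\to\cl M_\Lambda$, the same proposition applies to the two admissible endomorphisms $\psi\varphi$ and $\mathrm{id}$ of $\cl M_\Gamma$. So on any finite set we can make $(\Ad v)\psi\varphi$ as close to the identity as we please, with $v$ a unitary in $\vn(\Gamma)$. The same holds with the two groups interchanged.

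We may therefore choose inductively admissible maps $\varphi_n:\cl M_\Gamma\to\cl M_\Lambda$ and $\psi_n:\cl M_\Lambda\to\cl M_\Gamma$, together with increasing finite subsets $D_n$ and $E_n$ of the respective unit balls, such that
\begin{align*}
\|\psi_n\varphi_n(x)-x\|_2&<2^{-n}\quad (x\in D_n), & \varphi_n(D_n)&\subseteq E_n,\\
\|\varphi_{n+1}\psi_n(y)-y\|_2&<2^{-n}\quad (y\in E_n), & \psi_n(E_n)&\subseteq D_{n+1}.
\end{align*}
We arrange also that $\bigcup_nD_n$ and $\bigcup_nE_n$ are dense in the unit balls. For $x\in D_n$,
$$\|\varphi_{n+1}(x)-\varphi_n(x)\|_2\le\|x-\psi_n\varphi_n(x)\|_2+\|\varphi_{n+1}\psi_n\varphi_n(x)-\varphi_n(x)\|_2<2^{1-n},$$
and a similar estimate holds for $\psi_n$ on $E_n$.

All these maps are isometric for $\|\cdot\|_2$. Hence they converge pointwise to trace preserving homomorphisms $\theta$ and $\theta'$, which are inverse to each other. Finally, $\theta(\vn(\Gamma))\subseteq\vn(\Lambda)$ and $\theta'(\vn(\Lambda))\subseteq\vn(\Gamma)$.
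\end{proof}

In the opposite direction, a Fourier coefficient argument resembling that of \cite[Theorem 3.1]{Ro} shows that the inclusion retains some information about the closure.

\begin{proposition}\label{galois}
Let $\Gamma$ be locally ICC. Restriction to $\cl C$ identifies the topological group of trace preserving automorphisms of $\cl M_\Gamma$ which fix $\vn(\Gamma)$ pointwise with the centralizer of $\overline\Gamma$ in $\Aut(X,\mu)$.
\end{proposition}

\begin{proof}
Let $\theta$ be such an automorphism, and write $\theta(c)=\sum_sa_s(c)u_s$ for $c\in\cl C$. Each map $a_s:\cl C\to\cl C$ is a contraction for $\|\cdot\|_2$. The relation $\theta(g(c))=u_g\theta(c)u_g^*$ gives $a_{gsg^{-1}}(g(c))=g(a_s(c))$.

Fix $s\ne e$. By Lemma \ref{avoid}, there are $g_n\to e$ in $\Gamma$ such that the elements $s_n=g_nsg_n^{-1}$ are distinct. Since $\sum_n\|a_{s_n}(c)\|_2^2<\infty$,
$$\|a_s(c)\|_2=\|a_{s_n}(g_n(c))\|_2\le\|a_{s_n}(c)\|_2+\|g_n(c)-c\|_2\to0 .$$
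Thus $\theta$, and likewise $\theta^{-1}$, maps $\cl C$ into itself. The restriction commutes with $\Gamma$, and hence with $\overline\Gamma$. Conversely, every element of the centralizer extends uniquely to an automorphism which fixes each $u_g$. Pointwise convergence on $\cl C$ is equivalent to pointwise convergence of the extensions.
\end{proof}

\begin{corollary}\label{compact}
For $i=1,2$, let $\Gamma_i$ be a countable dense amenable ICC subgroup of a compact metrizable group $K_i$, acting on $K_i$ by left translation. The two inclusions $\vn(\Gamma_i)\subseteq L^\infty(K_i)\rtimes\Gamma_i$ are isomorphic if and only if $K_1\cong K_2$ as topological groups.
\end{corollary}

\begin{proof}
The closure of $\Gamma_i$ is the group of left translations. Its open subgroups have finite index, so $\Gamma_i$ is locally ICC. Its centralizer is the group of right translations. The crossed products are factors, so any isomorphism preserves the trace. Now apply Theorem \ref{main} and Proposition \ref{galois}.
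\end{proof}

A second family of examples comes from locally symmetric spaces.

\begin{corollary}\label{lie}
Let $G$ be a connected noncompact simple Lie group with trivial centre and Iwasawa decomposition $G=KAN$. Let $\Delta$ be a lattice in $G$. Every countable dense subgroup $\Gamma$ of $AN$ is solvable and ICC, and its action on $G/\Delta$ is free and weakly mixing. Up to isomorphism, the inclusion $\vn(\Gamma)\subseteq L^\infty(G/\Delta)\rtimes\Gamma$ is independent of $\Gamma$.
\end{corollary}

\begin{proof}
By the Howe--Moore theorem \cite{HM}, the action of $G$ on $G/\Delta$ is mixing. So every unbounded subgroup is weakly mixing, and $G$ embeds as a closed subgroup of $\Aut(G/\Delta)$. In particular $\overline\Gamma=AN$. This group is connected and solvable, with trivial centre, so $\Gamma$ is amenable and locally ICC.

An element $g\ne e$ fixes $x\Delta$ only if $x^{-1}gx\in\Delta$. This confines $x$ to countably many cosets of the centralizer of $g$, which is a null set. Hence the action is free. The last assertion follows from Theorem \ref{main}.
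\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(a) Let $K=\bb Z_3\rtimes\bb Z_3^\times$ be the affine group of the $3$-adic integers. For a positive integer $a\equiv2\pmod 9$, let $\Gamma_a$ be the subgroup generated by $x\mapsto x+1$ and $x\mapsto ax$. This is the Baumslag--Solitar group $\bb Z[1/a]\rtimes\bb Z$, which is solvable and ICC. Since $a$ is a primitive root modulo $9$, its powers are dense in $\bb Z_3^\times$. So $\Gamma_a$ is dense in $K$, and its action on $K$ is free, ergodic and profinite. Corollary \ref{compact} shows that the inclusions are all isomorphic. The groups are distinguished by their abelianizations $\bb Z\times\bb Z/(a-1)\bb Z$.

(b) Apply Corollary \ref{lie} to $G=\mathrm{PSL}_2(\bb R)$, where $AN$ is the group of maps $x\mapsto ax+b$ with $a>0$. If $\alpha,\beta>0$ are algebraically independent, then $x\mapsto x+1$, $x\mapsto\alpha x$ and $x\mapsto\beta x$ generate a dense subgroup $\Gamma_{\alpha,\beta}\cong\bb Z\wr\bb Z^2$.

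Suppose that the actions of $\Gamma_{\alpha,\beta}$ and $\Gamma_{\alpha',\beta'}$ are conjugate. The conjugating transformation normalizes their common closure. It therefore induces a continuous automorphism of $AN$ which carries one subgroup onto the other. Such an automorphism acts on the commutator subgroup $N\cong\bb R$ by a nonzero scalar, so it preserves the slope $a$ of every element. Hence $\alpha,\beta$ and $\alpha',\beta'$ generate the same subgroup of $\bb R^\times$. There is a continuum of these subgroups.
\end{proof}

\begin{remark}
The group $H=\Aut([0,1])$ is connected and has trivial centre. Its diagonal action embeds it as a closed subgroup of $\Aut([0,1]^{\bb N})$, and every nontrivial element acts freely. So all countable dense amenable subgroups of $H$ give the same inclusion. One such subgroup is the locally finite group of permutations of dyadic intervals. Here the closure is not locally compact.

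Nonamenable counterexamples also exist. Take the product of each action in Corollary \ref{examples}(a) with a fixed free ergodic profinite action of the free group $\bb F_2$.
\end{remark}

\section{Automorphisms when the group is not discrete}

In this section $\Gamma$ is a countable amenable subgroup of $\Aut(X,\mu)$ which is not discrete. It need not be ICC, and it may be abelian. Following \cite{IPV}, define the {\it height} of $x\in\vn(\Gamma)$ to be
$$\hgt(x)=\max_{g\in\Gamma}|\hat x(g)| .$$
Note that $|\hgt(x)-\hgt(y)|\le\|x-y\|_2$.

\begin{lemma}\label{central}
Given $\vp>0$ and a finite set $D\subset\cl M_\Gamma$, there is a unitary $w\in\vn(\Gamma)$ such that $\hgt(w)<\vp$ and $\|wx-xw\|_2<\vp$ for all $x\in D$.
\end{lemma}

\begin{proof}
We may assume that $D$ consists of finitely many elements of $\cl C$, together with the unitaries $u_s$ for $s$ in a finite set $S$. Choose $L>0$ with $e^{-L/4}<\vp/2$, and then $\delta>0$ with $(L+1)\delta^2<\vp^2/4$. Let $F\subset\Gamma$ be a nonempty finite set with $|sF\triangle F|\le\delta^2|F|$ for $s\in S$.

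For $g\in\Gamma\setminus\{e\}$, let $\nu_g$ be the image of the uniform probability measure on $F\times\{\pm1\}$ under the map $(h,\epsilon)\mapsto hg^\epsilon h^{-1}$. Put
$$Y_g=\sum_{k\in\Gamma}\nu_g(k)^{1/2}u_k .$$
Then $Y_g$ is self-adjoint and
$$\tau(Y_g)=0,\qquad \|Y_g\|_2=1,\qquad \|Y_g\|\le(2|F|)^{1/2},\qquad \|u_sY_gu_s^*-Y_g\|_2\le\delta\quad(s\in S).$$
The last estimate follows from $(\sqrt a-\sqrt b)^2\le|a-b|$.

Let $z_g=\exp(itY_g)$ and $\rho_{s,g}=\tau(u_sz_gu_s^*z_g^*)$. Expansion in $t$ gives
$$\tau(z_g)=1-\tfrac12t^2+O(t^3),\qquad \rho_{s,g}=1-\tfrac12t^2\|u_sY_gu_s^*-Y_g\|_2^2+O(t^3),$$
with constants depending only on $|F|$. If $|\tau(z_g)|^2>1/2$, then $\hgt(z_g)=|\tau(z_g)|$. We can therefore fix $t\in(0,1]$ so that, for all $g\ne e$ and $s\in S$,
\begin{equation}\label{step}
\hgt(z_g)\le1-t^2/4,\qquad |1-\rho_{s,g}|\le t^2\delta^2 .
\end{equation}

Now let $g\to e$ in $\Gamma\setminus\{e\}$, as is possible because $\Gamma$ is not discrete. The Fourier support of any fixed polynomial in $Y_g$ and $u_sY_gu_s^*$ is eventually contained in every neighbourhood of $e$. The unitaries $z_g$ and $u_sz_gu_s^*z_g^*$ are approximated in operator norm by such polynomials, uniformly in $g$. Hence, for fixed $c\in\cl C$ and $a\in\vn(\Gamma)$,
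\begin{gather}
\|z_gc-cz_g\|_2\to0,\label{lim1}\\
\tau(a\,u_sz_gu_s^*z_g^*)-\tau(a)\rho_{s,g}\to0,\label{lim2}\\
\limsup\,\hgt(az_g)\le(1-t^2/4)\hgt(a).\label{lim3}
\end{gather}
Here (\ref{lim1}) follows from (\ref{degree}), and (\ref{lim2}) holds because the supports eventually avoid each given element other than $e$. For (\ref{lim3}), it suffices to replace $\hat a$ by a finitely supported function, and $z_g$ by a polynomial $q_g$. When $g$ is close to $e$, multiplication is injective on $\supp\hat a\times\supp\hat q_g$, and so $\hgt(aq_g)=\hgt(a)\hgt(q_g)$.

Put $m=\lceil L/t^2\rceil$, so that $L\le mt^2\le L+1$. Define $w_0=1$ and $w_j=w_{j-1}z_{g_j}$ for $1\le j\le m$, where each $g_j$ is chosen sufficiently close to $e$ after $w_{j-1}$ has been fixed. Applying (\ref{lim2}) with $a=w_{j-1}^*u_sw_{j-1}u_s^*$ shows that
$$\tau(u_sw_ju_s^*w_j^*)-\tau(u_sw_{j-1}u_s^*w_{j-1}^*)\,\rho_{s,g_j}$$
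can be made arbitrarily small. In view of (\ref{step}) and (\ref{lim3}), we can arrange that $w=w_m$ satisfies
$$|1-\tau(u_swu_s^*w^*)|<mt^2\delta^2+\vp^2/4<\vp^2/2,\qquad \hgt(w)<e^{-mt^2/4}+\vp/2<\vp .$$
The first inequality gives $\|u_sw-wu_s\|_2<\vp$. By (\ref{lim1}), we can arrange at the same time that $\|wc-cw\|_2<\vp$ for $c\in D\cap\cl C$.
\end{proof}

Infinite products of almost central unitaries are a familiar source of outer automorphisms \cite{Co}. The control on heights ensures that the product moves $\cl C$.

\begin{theorem}\label{auto}
Let $\Gamma$ be a countable amenable subgroup of $\Aut(X,\mu)$ which acts freely and is not discrete. Then there is an automorphism $\theta$ of $\cl M_\Gamma$ such that $\theta(\vn(\Gamma))=\vn(\Gamma)$ and $\theta(\cl C)$ is not unitarily conjugate to $\cl C$ in $\cl M_\Gamma$.
\end{theorem}

\begin{proof}
Let $\bb E$ be the trace preserving conditional expectation onto $\cl C$. We first show that if $W\in\vn(\Gamma)$ is a unitary with $\hgt(W)<\vp$, then some unitary $c\in\cl C$ satisfies
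\begin{equation}\label{spread}
\|\bb E(WcW^*u_k^*)\|_2\le3\vp\qquad\text{for all }k\in\Gamma .
\end{equation}
Choose a finite set $S$ with $\sum_{g\notin S}|\hat W(g)|^2<\vp^2$. There is a unitary $c$ such that $|\tau(g(c)h(c)^*)|<\vp^2$ for all distinct $g,h\in S$. To see this, take a finite partition $\cl R$ of $X$, and give $c$ independent uniformly distributed phases on its atoms. For $g\ne e$, the mean of $|\tau(g(c)c^*)|^2$ is at most
$$\Big(\sum_{B\in\cl R}\mu(B\cap gB)\Big)^2+\max_{B\in\cl R}\mu(B).$$
This tends to zero along a refining sequence of partitions which separates points, since the action is free and $\Gamma$ is infinite.

Now $\bb E(WcW^*u_k^*)=\sum_g\alpha_g\,g(c)$, where $\alpha_g=\hat W(g)\overline{\hat W(k^{-1}g)}$. We have
$$\sum_g|\alpha_g|\le1,\qquad\sum_{g\notin S}|\alpha_g|\le\vp,\qquad\sum_g|\alpha_g|^2\le\vp^2 .$$
The part of the sum over $S$ has squared norm at most $2\vp^2$, and the remainder has norm at most $\vp$. This proves (\ref{spread}).

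Let $x_1,x_2,\dots$ be dense in the unit ball of $\cl M_\Gamma$. We construct unitaries $W_n=w_1\cdots w_n\in\vn(\Gamma)$ and $c_n\in\cl C$ by induction, starting from $W_0=1$. By Lemma \ref{central}, choose $w_n$ so that $\|w_nx-xw_n\|_2<2^{-n}$ whenever $x$ is one of
$$x_i,\quad W_{n-1}^*x_iW_{n-1}\quad(i\le n),\qquad c_1,\dots,c_{n-1}.$$
We may also require that $\hgt(W_n)<2^{-n}$, because
$$\hgt(W_{n-1}w_n)\le\|W_{n-1}-a\|_2+\|\hat a\|_1\hgt(w_n)$$
for every $a\in\vn(\Gamma)$ of finite Fourier support. Then choose $c_n$ to satisfy (\ref{spread}), with $W=W_n$ and $\vp=2^{-n}$.

Both $\Ad W_n$ and $\Ad W_n^*$ converge pointwise. So $\theta=\lim_n\Ad W_n$ is an automorphism which maps $\vn(\Gamma)$ onto itself. Moreover $\|\theta(c_n)-W_nc_nW_n^*\|_2\le2^{-n}$, and therefore
\begin{equation}\label{escape}
\|\bb E(\theta(c_n)u_k^*)\|_2\le4\cdot2^{-n},\qquad k\in\Gamma .
\end{equation}

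Suppose that $\theta(\cl C)=v\cl Cv^*$ for some unitary $v$. By Kaplansky's density theorem, there is a contraction $v_0$ with finite Fourier support $S_0$ such that $\|v-v_0\|_2<1/4$. Each unitary $\theta(c_n)$ is then within distance $1/2$ of $v_0\cl Cv_0^*$, whose elements are supported on the finite set $S_0S_0^{-1}$. Hence
$$\sum_{k\in S_0S_0^{-1}}\|\bb E(\theta(c_n)u_k^*)\|_2^2\ge3/4$$
for every $n$, contrary to (\ref{escape}).
\end{proof}

An infinite group with compact closure is not discrete, so Theorem \ref{auto} applies to every free compact action of an infinite amenable group. Recall that a transformation $T$ is {\it rigid} if $T^{n_k}\to e$ for some sequence $n_k\to\infty$. On a nonatomic space, the rigid weakly mixing transformations form a residual subset of $\Aut(X,\mu)$ \cite{Ha,KS}.

\begin{corollary}
If $T$ is rigid and weakly mixing, then some automorphism of $L^\infty(X)\rtimes_T\bb Z$ fixes the singular masa $\vn(\bb Z)$ pointwise and carries $L^\infty(X)$ to a Cartan subalgebra which is not unitarily conjugate to it. In particular, the automorphism conjecture of \cite{NS} fails for the generic transformation.
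\end{corollary}

\begin{proof}
Apply Theorem \ref{auto} to the group generated by $T$. The automorphism constructed there is a limit of conjugations by unitaries of the abelian algebra $\vn(\bb Z)$, so it fixes that algebra pointwise.
\end{proof}

\begin{thebibliography}{VDN}

\bibitem[AO]{AO} C. A. Akemann and P. A. Ostrand, Computing norms in group $C^*$-algebras, {\it Amer. J. Math.} {\bf 98} (1976), 1015--1047.

\bibitem[CD]{CD} I. Chifan and S. Das, Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces, {\it Math. Ann.} {\bf 378} (2020); arXiv:1903.07143.

\bibitem[Co]{Co} A. Connes, Almost periodic states and factors of type $\mathrm{III}_1$, {\it J. Funct. Anal.} {\bf 16} (1974), 415--445.

\bibitem[El]{El} G. A. Elliott, Towards a theory of classification, {\it Adv. Math.} {\bf 223} (2010), 30--48.

\bibitem[Ga]{Ga} J. Gabe, A new proof of Kirchberg's $\cl O_2$-stable classification, {\it J. Reine Angew. Math.} {\bf 761} (2020), 247--289.

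\bibitem[GS]{GS} V. Ya. Golodets and S. D. Sinel'shchikov, Classification and structure of cocycles of amenable ergodic equivalence relations, {\it J. Funct. Anal.} {\bf 121} (1994), 455--485.

\bibitem[Ha]{Ha} P. R. Halmos, In general a measure preserving transformation is mixing, {\it Ann. of Math.} {\bf 45} (1944), 786--792.

\bibitem[HM]{HM} R. E. Howe and C. C. Moore, Asymptotic properties of unitary representations, {\it J. Funct. Anal.} {\bf 32} (1979), 72--96.

\bibitem[IPV]{IPV} A. Ioana, S. Popa and S. Vaes, A class of superrigid group von Neumann algebras, {\it Ann. of Math.} {\bf 178} (2013), 231--286.

\bibitem[KS]{KS} A. B. Katok and A. M. Stepin, Approximations in ergodic theory, {\it Russian Math. Surveys} {\bf 22} (1967), no.~5, 77--102.

\bibitem[MT]{MT} T. Masuda and R. Tomatsu, Classification of minimal actions of a compact Kac algebra with amenable dual, {\it Comm. Math. Phys.} {\bf 274} (2007), 487--551.

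\bibitem[NS]{NS} S. Neshveyev and E. St\o rmer, Ergodic theory and maximal abelian subalgebras of the hyperfinite factor, {\it J. Funct. Anal.} {\bf 195} (2002), 239--261; arXiv:math/0112227.

\bibitem[Oc]{Oc} A. Ocneanu, {\it Actions of Discrete Amenable Groups on von Neumann Algebras}, Lecture Notes in Math. 1138, Springer, 1985.

\bibitem[Po1]{Po1} S. Popa, Free-independent sequences in type $\tto$ factors and related von Neumann algebras, {\it Ast\'erisque} {\bf 232} (1995), 187--202.

\bibitem[Po2]{Po2} S. Popa, Strong rigidity of $\tto$ factors arising from malleable actions of $w$-rigid groups, II, {\it Invent. Math.} {\bf 165} (2006), 409--451.

\bibitem[Po3]{Po3} S. Popa, Independence properties in subalgebras of ultraproduct $\tto$ factors, {\it J. Funct. Anal.} {\bf 266} (2014), 5818--5846.

\bibitem[Po4]{Po4} S. Popa, On the vanishing cohomology problem for cocycle actions of groups on $\tto$ factors, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 54} (2021).

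\bibitem[Ro]{Ro} G. Robertson, Abelian subalgebras of von Neumann algebras from flat tori in locally symmetric spaces, {\it J. Funct. Anal.} {\bf 230} (2006), 419--431.

\bibitem[VDN]{VDN} D. V. Voiculescu, K. J. Dykema and A. Nica, {\it Free Random Variables}, CRM Monograph Series 1, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
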